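\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title[Radial solutions of the mixed Lane--Emden equation]{The structure of radial solutions of the mixed local and nonlocal Lane--Emden equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the bounded positive radial solutions of
\[
\sum_{i=1}^m c_i(-\Delta)^{s_i}u=u^p\quad\text{in }\R^n,\qquad 0<s_1<\dots<s_m\le1,
\]
for $n\ge3$, $m\ge2$ and every $p>\frac{n+2s_1}{n-2s_1}$. The model case is $-\Delta u+(-\Delta)^su=u^p$. Each such solution is decreasing and is determined by $\alpha=u(0)$. If $p<\frac{n+2s_m}{n-2s_m}$, a solution exists exactly when $\alpha$ does not exceed a finite threshold $\alpha_*$. The threshold solution decays like $|x|^{2s_1-n}$, is nondegenerate, and up to translations is the only positive solution of finite energy. All the others have infinite energy and are asymptotic to the singular solution for the lowest order. If $p\ge\frac{n+2s_m}{n-2s_m}$, every $\alpha>0$ occurs and all solutions are of this second kind.
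\end{abstract}

\maketitle

\section{Introduction}

Our aim is to determine the positive radial solutions of
\begin{equation}\label{LE}
\LL u:=\sum_{i=1}^mc_i(-\Delta)^{s_i}u=u^p\quad\text{in }\R^n,
\end{equation}
where $n\ge3$, $m\ge2$, $c_i>0$, $0<s_1<\dots<s_m\le1$, and $(-\Delta)^s$ has symbol $|\xi|^{2s}$. The main example is $-\Delta+(-\Delta)^s$, which superposes Brownian motion and jumps. We write $p_s=\frac{n+2s}{n-2s}$.

For the Laplacian, shooting from $u(0)=\alpha$ gives a solution which crosses zero if $p<p_1$, decays fast if $p=p_1$, and decays slowly if $p>p_1$. By scaling, the outcome does not depend on $\alpha$. This is why one exponent governs both the ball and the whole space. For local equations without scaling invariance the three types may coexist, and their arrangement is described by structure theorems such as those of Yanagida--Yotsutani \cite{YY} and Erbe--Tang \cite{ET}.

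Barrios, Del Pezzo and Quaas \cite{BDQ} showed that \eqref{LE} has no single critical exponent. They found a positive solution of finite energy for each $p_{s_1}<p<p_{s_m}$, although for $-\Delta+(-\Delta)^s$ the threshold in star-shaped domains is $p_1$. For this operator they also constructed solutions near both ends of the interval by a Lyapunov--Schmidt reduction. Positive supersolutions exist exactly when $p>\frac n{n-2s}$, by Guo, Li and Xie \cite{GLX}. These results do not say how many solutions there are or how they are arranged. Uniqueness and nondegeneracy are listed as open in \cite{HS}, even for ground states.

Earlier uniqueness results concern other equations. Frank, Lenzmann and Silvestre \cite{FLS} treat solutions of Morse index one of $(-\Delta)^su+u=u^p$, and \cite{FW,JZZ} remove the index assumption on the line. For $-\Delta+(-\Delta)^s+1$ there are results for $s$ near $0$ or $1$ \cite{SZZ1} and on the line \cite{SZZ2}. Ground states of the mixed operator in a ball are studied in \cite{Gou}. Closest to the present paper is the work of Chan, Gonz\'alez, Huang, Mainini and Volzone \cite{CGHMV}. They classify radially decreasing solutions of the plasma problem for a single fractional Laplacian, where scaling reduces the question to one value of $\alpha$.

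\subsection*{Shooting for the mixed operator}
Throughout the paper we assume
\[
p>p_{s_1},\qquad\text{and set}\qquad\gamma:=\frac{2s_1}{p-1}.
\]
Thus $2\gamma<n-2s_1$ and $\gamma(p+1)<n$. For bounded continuous functions, $\LL u=f$ means that $\int u\,\LL\varphi=\int f\varphi$ for all $\varphi\in C_c^\infty(\R^n)$. Let $K>0$ be given by
\[
K^{p-1}=c_14^{s_1}\frac{\Gamma(\frac{n-\gamma}2)\,\Gamma(\frac\gamma2+s_1)}{\Gamma(\frac{n-\gamma}2-s_1)\,\Gamma(\frac\gamma2)},
\]
so that $K|x|^{-\gamma}$ solves $c_1(-\Delta)^{s_1}u=u^p$.

\begin{theorem}\label{T1}
For every $\alpha>0$ the equation $\LL u=u_+^p$ has exactly one bounded radial solution $u_\alpha$ with $u_\alpha(0)=\alpha$. It is strictly decreasing in $|x|$ and depends continuously on $\alpha$ in the uniform norm. As $|x|\to\infty$, it is of one of the following types:
\begin{itemize}
\item \emph{crossing}: $u_\alpha$ has a negative limit;
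\item \emph{fast}: $u_\alpha>0$ and $|x|^{n-2s_1}u_\alpha$ has a finite positive limit;
\item \emph{slow}: $u_\alpha>0$ and $|x|^\gamma u_\alpha\to K$.
\end{itemize}
\end{theorem}

\subsection*{The structure of the solution set}
The main result determines the type of each $u_\alpha$.

\begin{theorem}\label{T2}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $p_{s_1}<p<p_{s_m}$, there is $\alpha_*\in(0,\infty)$ such that $u_\alpha$ is slow for $\alpha<\alpha_*$, fast for $\alpha=\alpha_*$, and crossing for $\alpha>\alpha_*$.
\item If $p\ge p_{s_m}$, then $u_\alpha$ is slow for every $\alpha>0$.
\end{enumerate}
Hence the bounded positive radial solutions of \eqref{LE} are exactly the $u_\alpha$, with $0<\alpha\le\alpha_*$ in case \textup{(a)} and $\alpha>0$ in case \textup{(b)}.
\end{theorem}

This accounts for the loss of duality found in \cite{BDQ}. Crossing solutions, which play the role of solutions in balls, exist up to $p_{s_m}$. Positive solutions exist as soon as $p>p_{s_1}$. In between both families are present, and a single solution separates them.

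To describe that solution, let $\EE(u,v)=\sum_ic_i\int(-\Delta)^{s_i/2}u\,(-\Delta)^{s_i/2}v$ and $\EE(u)=\EE(u,u)$. Let $\DD$ be the Hilbert space of functions $u\in L^{p_{s_m}+1}(\R^n)$ with $\EE(u)<\infty$. The space $C_c^\infty$ is dense in $\DD$, and $\DD\hookrightarrow L^{p+1}$ for $p_{s_1}<p<p_{s_m}$.

\begin{theorem}\label{T3}
Let $p_{s_1}<p<p_{s_m}$ and $Q=u_{\alpha_*}$. Every positive weak solution of \eqref{LE} in $\DD$ is a translate of $Q$. The operator $\LL-pQ^{p-1}$ has Morse index one on $\DD$, and its kernel is spanned by $\partial_1Q,\dots,\partial_nQ$.
\end{theorem}

\begin{remark}
In particular the variational solutions and the Lyapunov--Schmidt solutions of \cite{BDQ} coincide once the constants in the equation are normalized. The concentration and spreading rates found there are therefore those of the minimizers. We do not treat nonradial solutions of infinite energy, nor the range $p\le p_{s_1}$, for which nonexistence is conjectured in \cite{BDQ}.
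\end{remark}

The uniqueness in Theorem~\ref{T1} comes from a Hamiltonian inequality in the spirit of \cite{CS,FLS}. Using it to show that $u(0)$ determines a decreasing solution is an idea of \cite{CGHMV}. The main step towards Theorem~\ref{T2} is a sliding argument. We contract one solution and show that its difference with a second solution stays in a cone defined through averages over balls, while the contraction is undone. This replaces the counting of intersections used for ODEs. The cone was suggested by the decomposition into normalized balls in \cite{DYY}. Since $\LL$ is not homogeneous, contraction produces an error term. The key fact, Lemma~\ref{error}, is that this error lies in the same cone if the amplitude is chosen correctly.

\subsection*{Organization of the paper}
Section~\ref{S2} collects properties of the Green function, and Section~\ref{S3} proves Theorem~\ref{T1}. In Section~\ref{S4} we study the cone and the error term. Theorems~\ref{T2} and~\ref{T3} are proved in Sections~\ref{S5} and~\ref{S6}.

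\section{Problem setting and notation}\label{S2}

We identify a radial function with its profile in $r=|x|$, and monotonicity always refers to $r$. Put $\Phi(t)=\sum c_it^{s_i}$, so that $\LL=\Phi(-\Delta)$.

\subsection{Kernels}
For $\lambda>0$, let $G_\lambda$ and $\widetilde G_\lambda$ be the kernels of $(\lambda-\Delta)^{-1}$ in $\R^n$ and $\R^{n+2}$. They are positive and strictly decreasing, with integral $1/\lambda$. We use three standard facts about radial functions. The first two hold for both kernels.
\begin{enumerate}[label=(K\arabic*)]
\item If $f\ge0$ is nonincreasing and nonconstant, then $(G_\lambda*f)'<0$ for $r>0$.
\item If $f\ge0$ vanishes in $B_R$, then $G_\lambda*f$ is subharmonic, hence nondecreasing, in $B_R$.
\item If $|x|g$ is bounded, then $G_\lambda*(xg)=x\,(\widetilde G_\lambda*g)$, where on the right the profile $g$ is regarded as a function on $\R^{n+2}$. This is Bochner's relation \cite[Ch.~IV]{SW}.
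\end{enumerate}

A function $h>0$ on $(0,\infty)$ is a complete Bernstein function if it extends analytically to $\mathbb C\setminus(-\infty,0]$ with $\operatorname{Im}h\ge0$ in the upper half-plane. In that case
\begin{equation}\label{CBF}
h(t)=a+bt+\int_{(0,\infty)}\frac t{t+\lambda}\,\nu(d\lambda),\qquad a,b,\nu\ge0,
\end{equation}
and $t/h(t)$ has the same form \cite[Ch.~6, 7]{SSV}. Applied to $\Phi$, this gives
\[
\frac1{\Phi(t)}=\int_{(0,\infty)}\frac{\sigma(d\lambda)}{t+\lambda},\qquad G:=\int G_\lambda\,\sigma(d\lambda),
\]
where $\sigma\geq0$ and $G$ is the Green function of $\LL$. It satisfies
\begin{equation}\label{G}
G(x)\le C|x|^{2s_i-n}\quad(1\le i\le m),\qquad\lim_{|x|\to\infty}|x|^{n-2s_1}G(x)=g_0>0,
\end{equation}
where $g_0|x|^{2s_1-n}$ is the Green function of $c_1(-\Delta)^{s_1}$. For the bound, use $G(r)|B_r|\le e\int Ge^{-|x|^2/r^2}$ and Plancherel's formula. For the limit, note that the decreasing functions $L^{n-2s_1}G(Lx)$ converge as distributions when $L\to\infty$, hence pointwise.

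For $M>0$ let $P_M$ be the probability density with symbol $M/(M+\Phi)$. It is also a positive superposition of the $G_\lambda$. It is an approximate identity as $M\to\infty$, and $M^{-1}P_M\uparrow G$ as $M\downarrow0$. If $z,f$ are bounded and continuous and $\LL z=f$, mollification gives
\begin{equation}\label{yosida}
\LL_Mz:=M(z-P_M*z)=P_M*f.
\end{equation}
Thus $\LL_Mz\to f$ locally uniformly as $M\to\infty$.

Finally, let $f$ be radial and continuous with $f\to0$ at infinity, and let $y=G_\lambda*f$. Then $y\to0$ and $-fy'=\frac12(y'^2-\lambda y^2)'+\frac{n-1}ry'^2$. Hence, whenever the integral converges,
\begin{equation}\label{ham}
\int_0^\infty f\,(G_\lambda*f)'\,dr\le0.
\end{equation}

\subsection{The integral equation}

\begin{lemma}\label{rep}
Let $u$ be bounded and continuous, and $\rho=u_+^p$. Then $\LL u=\rho$ if and only if $u=G*\rho-\ell$ for a constant $\ell\ge0$. In that case $\inf G*\rho=0$ and $u$ is Lipschitz. So is $G*\eta$ for every Lipschitz $\eta$ with $0\le\eta\le\rho$.
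\end{lemma}

\begin{proof}
The ``if'' part follows from Fubini's theorem. Conversely, let $M\downarrow0$ in \eqref{yosida}. Then $G*\rho$ is bounded and $P_M*u\to h:=u-G*\rho$. Passing to the limit in $P_1*P_M*u=P_M*u-P_1*P_M*\rho$ gives $P_1*h=h$. By the Choquet--Deny theorem $h$ is a constant $-\ell$. We have $\inf u\le-\ell$, so $\inf G*\rho=0$. Also $\ell\ge0$, because $\int G=\infty$.

Split $G=G^0+G^1$, where $G^1=\int_{\lambda>\Lambda}G_\lambda\,d\sigma$ and $\Lambda$ is so large that $p\|u\|_\infty^{p-1}\|G^1\|_{L^1}\le\frac12$. For $0\le\eta\le\rho$, the function $G^0*\eta$ is bounded and has bounded Laplacian, so it is Lipschitz. This proves the last claim. It also gives $\|u(\cdot+e)-u\|_\infty\le C|e|+\frac12\|u(\cdot+e)-u\|_\infty$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S3}

We prove in turn monotonicity, uniqueness, existence and the behaviour at infinity.

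\step{Step 1: Monotonicity.}
Let $u=G*\rho-\ell$ be a bounded radial solution with $u(0)>0$. Set
\[
u^*(r)=\min_{[0,r]}u,\qquad\rho^*=(u^*)_+^p,\qquad\eta=\rho-\rho^*\ge0.
\]
By Lemma~\ref{rep} there is a sequence $R\to\infty$ along which $u(R)=u^*(R)$ and $G*\rho(R)\to0$. On each component of $\{u>u^*\}$ the function $\rho^*$ is constant, and $u$ takes the same value at both ends. Hence $\int_0^R\eta u'\,dr=0$.

Put $\eta_0=\eta1_{B_R}$ and $\eta_1=\eta-\eta_0$, which are Lipschitz. Integrating \eqref{ham} against $\sigma$ gives $\int\eta_0(G*\eta_0)'\,dr\le0$; Fubini's theorem applies after moving the derivative onto $\eta_0$. By (K2), $G*\eta_1$ is nondecreasing in $B_R$. Therefore
\[
-\int_0^R\eta\,(G*\rho^*)'\,dr\le\int_0^R\eta\,(G*\eta_1)'\,dr\le\|\rho\|_\infty\,G*\rho(R)\to0.
\]
Since $G*\rho^*$ is strictly decreasing by (K1), we get $\eta\equiv0$. So $\rho=\rho^*$, and $u$ decreases strictly to $-\ell$.

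\step{Step 2: Uniqueness.}
Let $u,\tilde u$ be two such solutions with $u(0)=\tilde u(0)$, and let $z=u-\tilde u$. Then
\[
f:=u_+^p-\tilde u_+^p=Vz,\qquad V=p\int_0^1(\tilde u+\theta z)_+^{p-1}\,d\theta.
\]
The function $V$ tends to $0$ and is strictly decreasing where it is positive. We integrate \eqref{ham} against $\sigma$. This is legitimate because $G_\lambda*f$ is the difference of two decreasing functions whose values at $0$ are $\sigma$-integrable. As $z(0)=0$, we obtain
\[
0\ge\int_0^\infty Vzz'\,dr=\frac12\int_0^\infty z^2\,d(-V).
\]
Hence $f=Vz\equiv0$. So $z$ is constant, and therefore zero.

\step{Step 3: Existence.}
There is $c>0$ such that
\begin{equation}\label{drop}
G*1_{B_t}(r/2)-G*1_{B_t}(r)\ge c\,r^{2s_1}\qquad\text{for }1\le r\le t\le2r.
\end{equation}
Indeed, the left side divided by $r^{2s_1}$ is a positive continuous function of $(r,t/r)$. By \eqref{G} it extends to a positive continuous function on $[1,\infty]\times[1,2]$.

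Fix $\Lambda>\alpha^p$ with $c(1-2^{-\gamma p})\Lambda\ge2^\gamma\Lambda^{1/p}$. Let $X$ be the closed convex set of continuous, radial, nonincreasing $\rho$ with $0\le\rho\le\min\{\alpha^p,\Lambda r^{-\gamma p}\}$. Define
\[
u=\alpha+G*\rho-G*\rho(0),\qquad T\rho=\min\{u_+^p,\Lambda r^{-\gamma p}\}.
\]
Since $\gamma p>2s_1$, \eqref{G} shows that $T\colon X\to X$ is continuous and compact in the uniform norm. By Schauder's theorem it has a fixed point $\rho$.

Suppose that $u_+^p(r)\ge\Lambda r^{-\gamma p}$ for some $r$. Then $r>1$ and $\rho(r)-\rho(2r)\ge(1-2^{-\gamma p})\Lambda r^{-\gamma p}$. Writing $\rho$ as a superposition of the functions $1_{B_t}$ and using \eqref{drop}, we find
\[
u(r/2)\ge u(r/2)-u(r)\ge c(1-2^{-\gamma p})\Lambda r^{-\gamma}\ge\Lambda^{1/p}(r/2)^{-\gamma}.
\]
So the same inequality holds at $r/2$, and repeating this contradicts $r>1$. Thus $\rho=u_+^p$ and $u(\infty)\le0$, so $u=u_\alpha$. One $\Lambda$ serves for all $\alpha$ in a bounded set. Continuity in $\alpha$ then follows from compactness and Step~2.

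\step{Step 4: Fast decay.}
If $\ell>0$, then $u$ is crossing. From now on $\ell=0$, so $u>0$.

If $\rho\in L^1$, then $\rho=o(r^{-n})$ by monotonicity. The region $|x-y|<|x|/2$ therefore contributes $o(|x|^{2s_1-n})$ to $G*\rho(x)$. By dominated convergence in the remaining region,
\begin{equation}\label{fast}
|x|^{n-2s_1}u(x)\to g_0\int\rho.
\end{equation}

In general $u(r)\ge\rho(r)|B_r|G(2r)$, and \eqref{G} gives $u\le Cr^{-\gamma}$. We claim that $r^\gamma u\to0$ implies $\rho\in L^1$. In that case, for each $\varepsilon>0$,
\[
u\le C_\varepsilon(1+r)^{2s_1-n}+\varepsilon\,\mathcal Tu,\qquad\mathcal Tf:=|x|^{2s_1-n}*(|x|^{-2s_1}f).
\]
For $0<\theta<n-2s_1$ we have $\mathcal Tr^{-\theta}=C_\theta r^{-\theta}$. Fix $\theta\in(n/p,n-2s_1)$ and $\varepsilon<1/\max\{C_\theta,C_\gamma\}$. Iterating the inequality, starting from $u\le Cr^{-\gamma}$, gives $u\le Cr^{-\theta}$. This proves the claim.

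\step{Step 5: Slow decay.}
It remains to show that the bounded function $U(t)=e^{\gamma t}u(e^t)$ tends to $0$ or $K$ as $t\to\infty$. We reduce the limit equation to a family of ODEs; for related expansions see \cite{Ao,CCH}.

Let $t_j\to\infty$. By Helly's theorem, \eqref{G} and dominated convergence, a subsequence of $e^{\gamma t_j}u(e^{t_j}\cdot)$ converges to a nonincreasing solution of $u_\infty=g_0|x|^{2s_1-n}*u_\infty^p$. This limit is continuous for $r>0$, so $U(t_j+\cdot)\to Z$ locally uniformly, where $Z(t)=e^{\gamma t}u_\infty(e^t)$.

For $r<r'=|y|$, the mean of $|x-y|^{2s_1-n}$ over $|x|=r$ is
\[
(r')^{2s_1-n}\,{}_2F_1\big(\tfrac n2-s_1,1-s_1;\tfrac n2;(r/r')^2\big).
\]
The Taylor coefficients of this series are positive and $O(k^{-2s_1})$. Hence $Z=\sum_{k\ge0}e_kY_k$, where $e_k>0$, $\sum e_k/(k+1)<\infty$, and
\[
Y_k(t)=\int_0^\infty e^{-a_k\xi}Z^p(t-\xi)\,d\xi+\int_0^\infty e^{-b_k\xi}Z^p(t+\xi)\,d\xi
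\]
with $a_k=n-2s_1-\gamma+2k$ and $b_k=\gamma+2k$. Setting $\delta=a_k-b_k=n-2s_1-2\gamma>0$, we have
\[
Y_k''+\delta Y_k'-a_kb_kY_k=-(a_k+b_k)Z^p.
\]
For any bounded continuous $Z\ge0$, define $Y_k$ by the integrals above and set
\[
H[Z]=\frac{Z^{p+1}}{p+1}+\sum_k\frac{e_k}{2(a_k+b_k)}\big(Y_k'^2-a_kb_kY_k^2\big).
\]
The series converges uniformly, and $H$ is continuous under bounded, locally uniform convergence. A limit $Z$ as above is locally of bounded variation, so we may integrate $Z^p\,dZ=\sum e_kZ^pY_k'\,dt$ term by term. This gives
\[
H[Z](t_2)-H[Z](t_1)=-\delta\sum_k\frac{e_k}{a_k+b_k}\int_{t_1}^{t_2}Y_k'^2\,dt.
\]
Suppose the right side vanishes for some $t_1<t_2$. Then, for $t\in(t_1,t_2)$ and every $k$, the two integrals defining $Y_k(t)$ equal $Z^p(t)/a_k$ and $Z^p(t)/b_k$. By the Weierstrass theorem in the variable $e^{-2\xi}$, $Z$ is constant on $\R$. So either $H[Z]$ is strictly decreasing, or $Z\equiv0$, or $Z\equiv K$.

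Suppose that $H[U](t)$ has no limit as $t\to\infty$. Choose $h<h'$ strictly between its lower and upper limits, with $h\ne H[0],H[K]$. There are intervals $[t_j,t_j']$, $t_j\to\infty$, on which $H[U]\ge h$ and which have endpoint values $h$ and $h'$. A limit $Z$ of $U(t_j+\cdot)$ has $H[Z](0)=h$, so $H[Z]<h$ on $(0,\infty)$. This forces $t_j'-t_j\to0$ along the subsequence, and then $h'=h$, a contradiction. Thus $H[U]$ converges, and every limit $Z$ is $0$ or $K$. Since $U$ is continuous, it tends to $0$ or to $K$.\qed

\section{A cone of radial functions}\label{S4}

\subsection{The cone}
For radial $z\in L^2_{\rm loc}$, let $\bar z(r)$ be the mean of $z$ over $B_r$. Then $r\bar z'=-n(\bar z-z)$. For $R>0$ define
\[
J_Rz=\begin{cases}\bar z-z&\text{if }r<R,\\-z&\text{if }r\ge R,\end{cases}\qquad\CC_R=\{z:J_Rz\ge0\}.
\]
So $z\in\CC_R$ means that $\bar z$ is nonincreasing up to $R$ and $z\le0$ beyond $R$. We call $z$ \emph{balanced} if $\bar z(R)=0$. Differentiating $|B_r|\bar z\bar\phi$ shows that, if $z$ or $\phi$ is balanced,
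\begin{equation}\label{iso}
\int_{B_L}z\phi=\int_{B_L}J_Rz\,J_R\phi\qquad\text{for }L\ge R.
\end{equation}

A balanced $z$ is recovered from $J_Rz$ through $\bar z(r)=n\int_r^RJ_Rz(t)\,dt/t$ for $r<R$. By Hardy's inequalities, $J_R$ maps the balanced functions bijectively onto the radial functions in $L^2_{\rm loc}$. It is also bounded on radial $L^q$ functions for $q>1$, uniformly in $R$. Hence each balanced $z$ splits as
\[
z=z^\oplus-z^\ominus,\qquad J_Rz^\oplus=(J_Rz)_+,\quad J_Rz^\ominus=(J_Rz)_-,
\]
where $z^\oplus,z^\ominus\in\CC_R$ are balanced and $\int z^\oplus z^\ominus=0$. Both parts are bounded if $z$ is bounded and Lipschitz.

\begin{lemma}\label{cone}
Let $z\in\CC_R$ be balanced.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $V\ge0$ is bounded and nonincreasing, then $Vz\in\CC_R$.
\item If $z$ is bounded, then $P_M*z\in\CC_R$.
\end{enumerate}
\end{lemma}

\begin{proof}
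(a) By superposition it suffices to take $V=1_{B_t}$, $0<t\le\infty$. The claim then follows from $\bar z\ge0$ on $(0,R)$.

(b) It suffices to treat $G_\lambda$. Put $z_0=z1_{B_R}$ and $z_1=z-z_0\le0$. By (K2), $G_\lambda*z_1\in\CC_R$. Next, $nz_0=\operatorname{div}(x\bar z_0)$, where $\bar z_0\ge0$ is nonincreasing and vanishes for $r\ge R$. By (K3), $\overline{G_\lambda*z_0}=\widetilde G_\lambda*\bar z_0$, which is nonincreasing. Finally, let $\psi\ge0$ be a radial test function vanishing in $B_R$. By \eqref{iso} and (K2),
\[
\int\psi\,G_\lambda*z_0=\int_{B_R}J_Rz\,J_R(G_\lambda*\psi)\le0.
\]
Hence $G_\lambda*z_0\le0$ outside $B_R$.
\end{proof}

Consequently, if $z$ is bounded, Lipschitz and balanced, and $z^\ominus$ has compact support, then
\begin{equation}\label{off}
\int z^\ominus\LL_Mz^\oplus=-M\int z^\ominus P_M*z^\oplus\le0.
\end{equation}
The symbol of $\LL_M$ increases to $\Phi$. So for balanced $z\in C_c^\infty$, \eqref{off} yields $\EE(z^\oplus+z^\ominus)\le\EE(z)$. By density and lower semicontinuity, every balanced $z\in\DD$ satisfies
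\begin{equation}\label{lattice}
z^\oplus,z^\ominus\in\DD,\qquad\EE(z^\oplus,z^\ominus)\le0.
\end{equation}

\begin{lemma}\label{MP}
Let $p<p_{s_m}$. Let $z$ be bounded, Lipschitz and balanced, with $\LL z=Vz+F$. Assume that $V,F$ are radial, bounded and continuous, $V\ge0$ is nonincreasing, and $J_RF>0$ for $r>0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $z\in\CC_R$, then $J_Rz>0$ for $r\ne0,R$.
\item Suppose either that $z<0$ outside a ball, or that $z\in\DD$, $V\in L^{\frac{p+1}{p-1}}$ and $F\in L^1$. Then $\phi=z^\ominus$ belongs to $\DD$ and $\EE(\phi)\le\int V\phi^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At a zero of $J_Rz$, Lemma~\ref{cone}(b) gives $J_R\LL_Mz\le0$. Letting $M\to\infty$, we get $J_R(Vz+F)\le0$ there. This contradicts Lemma~\ref{cone}(a).

(b) By \eqref{iso} and Lemma~\ref{cone}(a), $\int\phi(Vz^\oplus+F)\ge0$. Hence $-\int\phi(Vz+F)\le\int V\phi^2$. In the first case $\phi$ has compact support, and \eqref{off} gives $\int\phi\,\LL_M\phi\le-\int\phi\,\LL_Mz$. We conclude by letting $M\to\infty$. In the second case \eqref{lattice} gives $\EE(\phi)\le-\EE(z,\phi)=-\int\phi(Vz+F)$.
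\end{proof}

\subsection{The error produced by a dilation}

\begin{lemma}\label{pick}
Let $\mu\ne0$ be a finite positive measure on $[0,1]$. Let $g\ge0$ be bounded and nondecreasing on the support of $\mu$. Then $h(t)=\int t^\xi g(\xi)\,d\mu\big/\int t^\xi\,d\mu$ has the form \eqref{CBF} with $b=0$ and $\nu$ finite.
\end{lemma}

\begin{proof}
The function $h$ is bounded on $(0,\infty)$. For $\theta=\arg t\in(0,\pi)$ the denominator does not vanish, and $\operatorname{Im}h(t)$ has the sign of
\[
\iint\big(g(\xi)-g(\xi')\big)\sin\big((\xi-\xi')\theta\big)|t|^{\xi+\xi'}\,d\mu\,d\mu\ge0.\qedhere
\]
\end{proof}

In the rest of this section $u$ is a crossing or fast solution, so that $\rho=u_+^p\in L^1$. Put $w_i=c_i(-\Delta)^{s_i}u$. By Lemma~\ref{pick}, each $w_i+\dots+w_m$ is the convolution of $\rho$ with a finite measure. Thus the $w_i$ are bounded, continuous and integrable, and $\sum w_i=\rho$.

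For $\beta\ge0$ we define a probability vector $\pi(\beta)$ by
\[
\pi_i(\beta)=\frac{c_it^{s_i}}{\Phi(t)}\quad\text{if }\Phi(t)=\beta>0,\qquad\pi(0)=(1,0,\dots,0).
\]
It is continuous in $\beta$. If $d_1<\dots<d_m$, then $\sum d_i\pi_i(\beta)$ is nondecreasing in $\beta$, because its derivative in $\log t$ is the covariance of $(d_i)$ and $(s_i)$.

\begin{lemma}\label{error}
Let $R\ge0$ and $\beta=pu_+^{p-1}(R)$. Let $d_1<\dots<d_m$ satisfy $\sum d_i\pi_i(\beta)=0$. Then $F=\sum d_iw_i$ satisfies $F<0$ on $[R,\infty)$ and $\bar F>F$ on $(0,R)$.
\end{lemma}

\begin{proof}
\emph{Step 1: A representation of $F$.}
We claim that Lemma~\ref{pick} applies to
\[
h(t)=\frac{\sum d_ic_it^{s_i}}{\Phi(t)-\beta}.
\]
For $\beta=0$ this is clear, since then $d_1=0$. For $\beta=\Phi(t_0)>0$, put $x=t/t_0$ and $\pi_i=\pi_i(\beta)$. Using $x^s-1=\log x\int_0^sx^\xi\,d\xi$, we get
\[
h=\frac{\sum d_i\pi_i(x^{s_i}-1)}{\sum\pi_i(x^{s_i}-1)}=\frac{\int_0^{s_m}x^\xi\sum_{s_i>\xi}d_i\pi_i\,d\xi}{\int_0^{s_m}x^\xi\sum_{s_i>\xi}\pi_i\,d\xi}.
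\]
The quotient of the two inner sums vanishes at $\xi=0$ and is nondecreasing, which proves the claim. In both cases $h(0)=0$ and $h\not\equiv0$. Let $S=\rho-\beta u=(\LL-\beta)u$. Taking Fourier transforms gives $F=h(-\Delta)S$, that is,
\begin{equation}\label{Frep}
F=\int(S-\lambda G_\lambda*S)\,\nu(d\lambda),\qquad\nu\ge0,\quad\nu\ne0.
\end{equation}

\step{Step 2: The region $r\ge R$.}
The convex function $y\mapsto y_+^p-\beta y$ is minimal at $y=u(R)$. So the nonconstant function $S$ attains its global minimum at $r=R$, and \eqref{Frep} gives $F(R)<0$. For $r>R$ put $\theta=\sum d_i\pi_i(pu_+^{p-1}(r))\le0$. The case just proved, with $r$ and $d_i-\theta$ in place of $R$ and $d_i$, gives $F(r)<\theta\rho(r)\le0$.

\step{Step 3: The function $\chi=-u'/r$.}
Let $V=pu_+^{p-1}$ and $\widetilde G=\int\widetilde G_\lambda\,d\sigma$. By (K3), $\chi>0$ is a fixed point of the operator $\mathcal K\phi=\widetilde G*(V\phi)$ in $\R^{n+2}$. It belongs to $L^2(\R^{n+2},V\,dx)$, since $u'$ is bounded and $\int r^{n-1}|\rho'|\,dr<\infty$. On this space $\mathcal K$ is symmetric and nonnegative, and
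\begin{equation}\label{schur}
\int V\phi\,(\phi-\mathcal K\phi)=\frac12\iint\widetilde G(x-y)(V\chi)(x)(V\chi)(y)\Big(\frac\phi\chi(x)-\frac\phi\chi(y)\Big)^2.
\end{equation}
So the spectrum of $\mathcal K$ lies in $[0,1]$, and its fixed points are the multiples of $\chi$. Hence $\mathcal K^j1_{B_1}$ converges to a positive multiple of $\chi$. All these iterates are nonincreasing by (K1). Thus $\chi$ is nonincreasing on $\{V>0\}$.

\step{Step 4: The region $r<R$.}
We have $\nabla S=-xg$ with $g=(V-\beta)\chi$. By (K3),
\[
S-\lambda G_\lambda*S=-\Delta G_\lambda*S=\operatorname{div}\big(x\,\widetilde G_\lambda*g\big).
\]
The mean of this function over $B_r$ is $n\,\widetilde G_\lambda*g(r)$. Now $g_+$ is nonincreasing and nonconstant by Step~3, and $g_-$ vanishes in $B_R$. By (K1) and (K2), the mean has negative derivative on $(0,R)$. Together with \eqref{Frep} this gives $\bar F>F$ there.
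\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{S5}

\subsection{The comparison principle}

\begin{proposition}\label{comp}
Let $p_{s_1}<p<p_{s_m}$. If $u$ is a crossing or fast solution and $\tilde u$ is a fast or slow solution, then $u(0)\ge\tilde u(0)$.
\end{proposition}

\begin{proof}
For $\tau>1$ and $R\ge0$ define
\[
\kappa=\kappa(\tau,R)=\sum_i\tau^{2s_i}\pi_i\big(pu_+^{p-1}(\tau R)\big),\qquad v(x)=\kappa^{\frac1{p-1}}u(\tau x),\qquad z=v-\tilde u.
\]
The function $\kappa$ is continuous, is nonincreasing in $R$, and lies in $[\tau^{2s_1},\tau^{2s_m}]$. By scaling,
\begin{equation}\label{zeq}
\LL z=Vz+F,\qquad F(x)=\kappa^{\frac1{p-1}}\sum_i(\tau^{2s_i}-\kappa)\,w_i(\tau x),
\end{equation}
where $V=p\int_0^1(\tilde u+\theta z)_+^{p-1}\,d\theta$ is nonincreasing. The choice of $\kappa$ is exactly the one required by Lemma~\ref{error}. So $J_RF>0$ for $r>0$ if $R>0$, and $F(0)<0$ if $R=0$.

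Let $D(\tau,R)=\bar z(R)$, with $D(\tau,0)=z(0)$. We call a pair $(\tau,R)$ with $R>0$ \emph{balanced} if $D(\tau,R)=0$, and \emph{good} if in addition $z\in\CC_R$. We shall show that every $\tau>1$ belongs to a good pair.

Lemma~\ref{MP}(b) applies to every balanced pair: either both solutions are fast and $z\in\DD$, or $z<0$ outside a ball. Outside $B_R$ the function $\phi=z^\ominus$ equals $-z_+$, so it vanishes unless $v>\tilde u$. Therefore
\begin{equation}\label{narrow}
\EE(\phi)\le\int W\phi^2,\qquad W=pv_+^{p-1}+p\tilde u^{p-1}1_{B_R}.
\end{equation}
With $q=\frac{p+1}{p-1}$, Sobolev's inequality gives $\int W\phi^2\le C_0\|W\|_{L^q}\EE(\phi)$.

\step{Step 1: Large $\tau$.}
Let $t\ge0$ be defined by $\Phi(t)=pu_+^{p-1}(\tau R)$. Then $\kappa\le\tau^{2s_1}\sum_i\frac{c_i}{c_1}(\tau^2t)^{s_i-s_1}$. Hence, if $\tau\to\infty$ while $\tau^2t$ stays bounded,
\begin{equation}\label{small}
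\|v_+^{p-1}\|_{L^q}=C\kappa\tau^{-n/q}\le C\tau^{2s_1-n/q}\to0,
\end{equation}
because $p>p_{s_1}$.

Fix $R_0$ with $C_0p\|\tilde u^{p-1}\|_{L^q(B_{R_0})}\le\frac12$. For $R=R_0$ we have $c_1t^{s_1}\le C\tau^{-(n-2s_1)(p-1)}$, so $\tau^2t\to0$. By \eqref{small}, $D(\tau,R_0)<0$ for large $\tau$. On the other hand $\kappa(\tau,0)\to\infty$, so $D(\tau,0)>0$. Thus there is a balanced pair $(\tau,R)$ with $R<R_0$. For this pair either $t=0$ or
\[
\Phi(\tau^2t)=\kappa\Phi(t)=pv(R)^{p-1}\le p\,\bar v(R)^{p-1}\le p\,\tilde u(0)^{p-1}.
\]
So \eqref{small} applies again, and $C_0\|W\|_{L^q}<1$ for large $\tau$. By \eqref{narrow}, $\phi=0$, and the pair is good.

\step{Step 2: Openness.}
Let $(\tau,R)$ be good. By Lemma~\ref{MP}(a), $J_Rz>0$ almost everywhere. Hence $\bar z>0$ on $(0,R)$ and $\bar z<0$ on $(R,\infty)$. Since $\bar u(\tau R)>0$ and $\kappa$ is nonincreasing in $R$, the function $D(\tau,\cdot)$ changes sign strictly at $R$. So for any $\tau_j\to\tau$ there are balanced pairs $(\tau_j,R_j)$ with $R_j\to R$.

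Suppose that infinitely many of them are not good. Normalize the corresponding $\phi_j$ by $\EE(\phi_j)=1$. Then $1\le\int W_j\phi_j^2$ by \eqref{narrow}. The $W_j$ are uniformly bounded and have uniformly small tails in $L^q$. Hence $\|\phi_j\|_{L^2(B_L)}\ge c>0$ for some fixed $L>R$.

On the other hand, $J_{R_j}\phi_j$ is bounded in $L^{p+1}$ and vanishes outside the set $E_j=\{J_{R_j}z_j<0\}$. Since $J_Rz>0$ almost everywhere, $|E_j\cap B_L|\to0$. By \eqref{iso} and H\"older's inequality, $\|\phi_j\|_{L^2(B_L)}\to0$. This is a contradiction.

\step{Step 3: Closedness.}
Let $(\tau_j,R_j)$ be good, with $\tau_j\to\tau>1$ and $R_j\to R\in[0,\infty]$. The $z_j$ converge uniformly to a function $z$ satisfying \eqref{zeq}, where $\kappa=\tau^{2s_1}$ if $R=\infty$. If $0<R<\infty$, the pair $(\tau,R)$ is good. We exclude the other two cases.

If $R=0$, then $z\le0$ and $z(0)=0$. By \eqref{yosida}, $\LL z(0)\ge0$. But $\LL z(0)=F(0)<0$.

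If $R=\infty$, then $\bar z\ge0$ everywhere. This is impossible if $u$ is crossing or $\tilde u$ is slow, since then $\int_{B_r}z\to-\infty$. So both are fast. Letting $j\to\infty$ in $D(\tau_j,R_j)=0$ and using \eqref{fast}, we get
\[
\int\tilde u^p=\tau^{\gamma+2s_1-n}\int u^p=\int v^p,\qquad\text{that is,}\qquad\int Vz=0.
\]
An integration by parts gives $\int Vz\ge\int_0^\infty|B_r|\bar z(r)\,d(-V)$, and $V$ is strictly decreasing. Hence $z\equiv0$, and so $F\equiv0$. This is false: $F$ is a multiple of a dilate of $\sum(\tau^{2s_i}-\kappa)w_i$, whose Fourier transform does not vanish for small $\xi\ne0$.

\step{Step 4: Conclusion.}
By Steps 1--3, every $\tau>1$ belongs to a good pair. For such a pair $z(0)\ge\bar z(R)=0$. As $\tau\downarrow1$ we have $\kappa\to1$, and so $u(0)\ge\tilde u(0)$.
\end{proof}

\subsection{End of the proof}

\begin{lemma}\label{fin}
Let $p_{s_1}<p<p_{s_m}$. Every positive, radial, nonincreasing weak solution $u\in\DD$ of \eqref{LE} is a fast solution.
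\end{lemma}

\begin{proof}
We have $u=G*u^p$ and $u\in L^{p+1}$, so $u\le Cr^{-n/(p+1)}$. By \eqref{G} with $i=m$, a bound $u\le Cr^{-\theta}$ near the origin with $\theta p<n$ improves to one with any exponent $\theta'\geq0$ such that $\theta'>p\theta-2s_m$. Since $\frac n{p+1}<\frac{2s_m}{p-1}$, finitely many steps show that $u$ is bounded, hence continuous. Theorem~\ref{T1} applies, and slow solutions do not belong to $L^{p+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
(a) By \cite[Theorem 1.1]{BDQ}, equation \eqref{LE} has a positive, radial, nonincreasing weak solution $Q\in\DD$. It is fast by Lemma~\ref{fin}. Put $\alpha_*=Q(0)$. Proposition~\ref{comp} with $u=Q$ shows that fast and slow solutions have $\alpha\le\alpha_*$. With $\tilde u=Q$, it shows that crossing and fast solutions have $\alpha\ge\alpha_*$. Together with Theorem~\ref{T1} this proves (a).

(b) Suppose that $u$ is crossing or fast. For $y=G_\lambda*\rho$ the Pohozaev identity reads
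\[
\int\rho\,x\cdot\nabla y=\int|\nabla y|^2-\frac n2\int\rho y.
\]
We integrate against $\sigma$; each of the three integrands has a fixed sign. Let $I=\int\rho\,G*\rho$, so that $I\ge\int u_+^{p+1}$. With the unitary Fourier transform, we get
\[
\Big(\frac n2-\frac n{p+1}\Big)I\le\frac n2I-\frac n{p+1}\int u_+^{p+1}=\int\frac{|\xi|^2\Phi'(|\xi|^2)}{\Phi(|\xi|^2)^2}|\hat\rho|^2\,d\xi<s_mI.
\]
Hence $p<p_{s_m}$.
\end{proof}

\section{Proof of Theorem~\ref{T3}}\label{S6}

\step{Step 1: Uniqueness.}
Let $u\in\DD$ be a positive weak solution, so that $u=G*u^p$. Let $u_\Sigma$ be its reflection in the boundary of a half-space $\Sigma$. The kernel $G$ is strictly decreasing and maps $L^{(p+1)/p}$ to $L^{p+1}$. Therefore
\[
\|(u-u_\Sigma)_+\|_{L^{p+1}(\Sigma)}\le C\|u\|^{p-1}_{L^{p+1}(\Sigma\cap\{u>u_\Sigma\})}\|(u-u_\Sigma)_+\|_{L^{p+1}(\Sigma)}.
\]
Moreover, if $u\le u_\Sigma$ in $\Sigma$, the inequality is either strict or an identity. These are the two ingredients of the method of moving planes in integral form \cite{CLO}. It shows that $u$ is radial and nonincreasing about some point. By Lemma~\ref{fin} and Theorem~\ref{T2}, $u$ is a translate of $Q$.

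\step{Step 2: The generator of dilations lies in the cone.}
Apply the proof of Proposition~\ref{comp} with $u=\tilde u=Q$. Take good pairs $(\tau_j,R_j)$ with $\tau_j\downarrow1$ and $R_j\to R\in[0,\infty]$. Write $V=pQ^{p-1}$ and $\theta=\sum s_i\pi_i(V(R))$, where $V(\infty)=0$.

Testing \eqref{zeq} with $z_j$ gives $\EE(z_j)=\int V_jz_j^2+\int F_jz_j$. Here $\|F_j\|_{L^{(p+1)/p}}\le C(\tau_j-1)$. Outside a fixed large ball, the integral of $V_jz_j^2$ is at most $\frac12\EE(z_j)$. Inside that ball $|z_j|\le C(\tau_j-1)$, because $Q$ is Lipschitz. So $z_j/(\tau_j-1)$ is bounded in $\DD$. Its weak limit is
\[
\zeta=x\cdot\nabla Q+\frac{2\theta}{p-1}Q,\qquad\text{and}\qquad\LL\zeta-V\zeta=F_0:=2\sum_i(s_i-\theta)w_i.
\]
If $R=0$, then $\zeta\le0$, so $r^{2\theta/(p-1)}Q$ is nonincreasing. This is absurd, as it vanishes at $r=0$. If $R=\infty$, then $\theta=s_1$ and $\bar\zeta\ge0$, so $r^\gamma\bar Q$ is nondecreasing. This contradicts \eqref{fast}. Hence $0<R<\infty$, and $\zeta\in\CC_R$ is balanced. By Lemma~\ref{error}, $J_RF_0>0$ for $r>0$.

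\step{Step 3: Radial functions.}
The form $\int V\phi^2$ is weakly continuous on $\DD$. So it attains a maximum $\mu>0$ among balanced radial $\phi$ with $\EE(\phi)=1$. By \eqref{lattice} and Lemma~\ref{cone}(a), $\phi^\oplus+\phi^\ominus$ is also a maximizer, so we may assume that $\phi\in\CC_R$. Testing its Euler--Lagrange equation with $\zeta$ gives
\[
(1-\mu)\int V\phi\zeta=\mu\int F_0\phi>0.
\]
Since $\int V\phi\zeta\ge0$, we get $\mu<1$. Thus $\LL-V$ is positive on a hyperplane of the radial subspace. The problem $\mu\LL w=Vw$ therefore has at most one radial eigenvalue $\mu\ge1$, counted with multiplicity. This eigenvalue is $\mu=p$, with $w=Q$.

\step{Step 4: Nonradial functions.}
This step is standard; compare \cite{FLS,FW}. Let $w\in\DD$ solve $\mu\LL w=Vw$ with $\mu\ge1$. The functions $\partial_jQ\in\DD$ solve this equation for $\mu=1$. In that case we subtract a combination of them, so that $\int Vw\,\partial_jQ=0$ for all $j$.

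Fix a unit vector $e$ and let $y\mapsto y^e$ be the reflection in $e^\perp$. On functions that are odd under this reflection, $G$ acts through the kernel $G(x-y)-G(x-y^e)$, which is positive on $\{x\cdot e>0,\ y\cdot e>0\}$. Identity \eqref{schur} holds on the half-space for this kernel, with $-\partial_eQ>0$ in place of $\chi$. It shows that the odd part of $w$ is zero if $\mu>1$. If $\mu=1$, the odd part is a multiple of $\partial_eQ$, hence zero by orthogonality. As $e$ is arbitrary, $w$ is radial, and Step~3 completes the proof.\qed

\end{document}
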